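\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\bbR}{\mathbb R}
\newcommand{\calB}{\mathcal B}
\newcommand{\calE}{\mathcal E}
\newcommand{\calL}{\mathcal L}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calR}{\mathcal R}
\newcommand{\calT}{\mathcal T}
\newcommand{\calV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\brho}{\bar\rho}
\newcommand{\bth}{\bar\theta}
\newcommand{\Uap}{U^{\mathrm{ap}}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Collapse and non-uniqueness near liquid Lane-Emden stars]{On collapse and loss of uniqueness near liquid Lane-Emden stars}
\author{Claude}
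\date{Autonomous unpublished manuscript}

\begin{abstract}
For adiabatic exponents in $[1,\frac65)$, we show that a small smooth perturbation of the envelope makes a liquid Lane-Emden star of large central density collapse in finite time. The velocity stays uniformly small, and the central density blows up at a prescribed rate, which can be arbitrarily fast. The same smooth data generate a continuum of energy conserving solutions past the collapse, each of which is smooth except at one point of spacetime. We obtain the collapse by solving the Euler-Poisson system with the radius as evolution variable, and the non-uniqueness from the fastest growing mode of the star.
\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

We study a barotropic liquid that moves under its own gravity. It fills a bounded region $\calB(t)\subset\bbR^3$, where its density $\rho$ and velocity $u$ obey the Euler-Poisson system
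\begin{equation}\label{EP}
\begin{gathered}
\rho_t+\div(\rho u)=0,\qquad \rho(u_t+u\cdot\nabla u)+\nabla P+\rho\nabla\psi=0,\\
\psi(t,x)=-\int_{\calB(t)}\frac{\rho(t,y)}{|x-y|}\,dy,\qquad P=\rho^\gamma-1 .
\end{gathered}
\end{equation}
The surface is free:
\begin{equation}\label{BC}
P=0\ \text{ on }\partial\calB(t),\qquad \partial\calB(t)\text{ moves with the velocity }u.
\end{equation}
We write $c=(\gamma\rho^{\gamma-1})^{1/2}$ for the sound speed. All our solutions are spherically symmetric. We put $r=|x|$ and use the same letter for a radial vector field and its radial component. With $m(t,r)$ the mass inside the radius $r$, the system reads
\begin{equation}\label{rad}
\rho_t+\frac{(r^2\rho u)_r}{r^2}=0,\qquad u_t+uu_r+c^2\frac{\rho_r}{\rho}+\frac m{r^2}=0,\qquad m_r=4\pi r^2\rho .
\end{equation}
Throughout the paper
\[
1\le\gamma<\tfrac65,\qquad \alpha:=\frac2{2-\gamma}\in[2,\tfrac52),\qquad \beta:=\tfrac52-\alpha\in(0,\tfrac12].
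\]
This is the energy supercritical range.

Let $\brho_\kappa$ be the static solution of \eqref{rad} with a regular center and central density $\kappa$. Then
\begin{equation}\label{scal}
\brho_\kappa(r)=\kappa\brho_1(r/a),\qquad a:=\kappa^{-1/\alpha}.
\end{equation}
We use the following classical facts, see \cite{Chan,Lam1}. The function $\brho_1$ is smooth and positive on $\bbR^3$, it decreases in $r$, and $\brho_1/\brho_\infty\to1$ as $r\to\infty$, where
\begin{equation}\label{sing}
\brho_\infty(r):=\Big(\frac{R_\infty}{r}\Big)^{\alpha},\qquad R_\infty^2:=\frac{\gamma\alpha(3-\alpha)}{4\pi},
\end{equation}
is the singular static solution. For $\kappa>1$, the \emph{liquid Lane-Emden star} is the restriction of $\brho_\kappa$ to the ball of radius $R_\kappa$, where $\brho_\kappa(R_\kappa)=1$. Note that $R_\kappa\to R_\infty$ as $\kappa\to\infty$. For $\gamma=1$ these stars are the Bonnor-Ebert spheres \cite{Bon}, and $\brho_\infty=1/(2\pi r^2)$ is the singular isothermal sphere.

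These stars are unstable when $\kappa$ is large. We ask whether solutions that start near them can collapse, and whether the equations determine the motion afterwards.

\subsection{History and background}

Lam \cite{Lam1} found a growing mode for liquid stars with $1\le\gamma<\frac43$ and large central density. He later studied the turning point principle and non-radial linear stability \cite{Lam2,Lam3}. Hao and Miao \cite{HM} treated the nonlinear problem and showed that small perturbations leave a fixed $L^2$ neighborhood of the star. For gaseous stars, nonlinear instability is due to Jang \cite{Jang}, and Lin and Wu \cite{LW} have conditional results for general pressure laws. These theorems follow a solution only until it leaves a small neighborhood of the equilibrium. Cheng, Cheng and Lin \cite{CCL} went beyond that time on the expanding side.

Collapsing solutions have been found by other routes. For $\gamma=\frac43$ there are the homologous solutions of Goldreich and Weber \cite{GW}, from which Chen and Lin \cite{CL} recently obtained collapsing white dwarfs. Guo, Had\v zi\'c and Jang constructed collapse close to that of dust \cite{GHJ1}, and the self-similar Larson-Penston solution \cite{GHJ2}. With Schrecker they constructed the Yahil solutions \cite{GHJS1} and proved radial stability of the Larson-Penston solution \cite{GHJS2}.

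The work closest to ours is that of Sandine \cite{San1,San2}. For $1\le\gamma<\frac65$ he constructed self-similar solutions of Hunter type by matching a Lane-Emden core to a perturbation of $\brho_\infty$. Their central density is a multiple of $(T-t)^{-2}$, so their cores are never at rest: $\div u=-2/(T-t)$ at the center. In all these constructions the density blows up at a power rate.

Shu's theory of star formation \cite{Shu} suggests a different picture. It starts from the singular isothermal sphere at rest, which a cloud is supposed to approach through a sequence of equilibria. Since those equilibria are unstable, it has been doubted that this state can be reached \cite{Whit}.

Non-uniqueness from smooth data is known for the two-dimensional isentropic Euler system \cite{CKMS}. It is obtained by convex integration after a discontinuity has formed. Jia and \v Sver\'ak \cite{JS} proposed to derive non-uniqueness from the instability of a solution that is singular at the initial time. This was carried out for incompressible fluids with an external force by Vishik \cite{Vis} and by Albritton, Bru\'e and Colombo \cite{ABC}.

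\subsection{Statement of the main results}

We call a smooth function $\ell:[0,T)\to[0,\infty)$ \emph{admissible} if $\ell=0$ on $[0,T/2]$, $\ell(t)\to\infty$ as $t\to T$, and
\begin{equation}\label{adm}
|\ell^{(i)}(t)|\le C_{i,\eta}\,e^{\eta\ell(t)}\qquad\text{for all }i\ge1,\ \eta>0 .
\end{equation}

\begin{theorem}[Collapse]\label{thm1}
Let $1\le\gamma<\frac65$. There is $T_0>0$ such that the following holds. Let $0<T\le T_0$, let $\ell$ be admissible, and let $\kappa_0$ be sufficiently large. Put
\[
\kappa(t):=\kappa_0e^{\ell(t)},\qquad \eps:=\kappa_0^{-(6-5\gamma)/4}.
\]
Then \eqref{EP}--\eqref{BC} has a spherically symmetric $C^\infty$ solution on $[0,T)$, with $\calB(t)=\{r<R_{\kappa_0}\}$. It has the same mass as the liquid Lane-Emden star of central density $\kappa_0$ and coincides with it near the surface. Moreover:
\begin{enumerate}[\quad(1)]
\item The initial perturbation is supported in an annulus $0<r_1\le r\le r_2<R_{\kappa_0}$, and
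\[
\|\rho(0)-\brho_{\kappa_0}\|_{C^k}+\|u(0)\|_{C^k}\le C_k\eps\qquad\text{for every }k .
\]
\item The central density is $\rho(t,0)=\kappa(t)$.
\item For $0\le t<T$ and $r\le R_{\kappa_0}$,
\[
\Big|\frac{\rho(t,r)}{\brho_{\kappa(t)}(r)}-1\Big|\le C\eps r^{3/2},\qquad |u(t,r)|\le C\eps r^{1/2}.
\]
\item Away from the center the solution extends smoothly to $t=T$, and
\[
|\rho(T,r)-\brho_\infty(r)|+|u(T,r)|\le C_N\eps r^N\qquad\text{for every }N.
\]
\end{enumerate}
The constants $r_1,r_2,C,C_k,C_N$ do not depend on $\kappa_0$.
\end{theorem}

To describe what happens after the time $T$, we write the equations and the energy balance as
\begin{equation}\label{weak}
\begin{gathered}
\rho_t+\div(\rho u)=0,\qquad
(\rho u)_t+\div\Big(\rho u\otimes u+PI+\frac{\nabla\psi\otimes\nabla\psi}{4\pi}-\frac{|\nabla\psi|^2}{8\pi}I\Big)=0,\\
\mathsf e_t+\div\big((\mathsf e+P)u\big)=-\rho u\cdot\nabla\psi,\qquad \mathsf e:=\tfrac12\rho|u|^2+\rho\int_1^\rho\frac{P(z)}{z^2}\,dz .
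\end{gathered}
\end{equation}

\begin{theorem}[Loss of uniqueness]\label{thm2}
For each solution constructed in Theorem \ref{thm1} there are a time $t_1>T$ and a continuum of distinct spherically symmetric extensions to $[0,t_1]$. Each of them
\begin{enumerate}[\quad(1)]
\item is a $C^\infty$ solution of \eqref{EP}--\eqref{BC}, with positive density and bounded velocity, away from the single point $(t,x)=(T,0)$;
\item satisfies \eqref{weak} in the sense of distributions across that point, and conserves mass and total energy on $[0,t_1]$.
\end{enumerate}
\end{theorem}

\begin{remark}
The solutions of Theorem \ref{thm2} have the same $C^\infty$ initial data. They involve no external force, shock, vorticity or point mass. Hence the usual energy admissibility conditions do not select one of them. We know of no earlier non-uniqueness result of this kind for the Euler-Poisson system.
\end{remark}

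\begin{remark}
Near $T$ one can take $\ell=|\log(T-t)|^{1+z}$ with $z>0$. One can also take $\ell=1/f$ for any $f\in C^\infty([0,T])$ that is positive on $[0,T)$ and vanishes at $T$, since then $|\ell^{(i)}|\lesssim(1+\ell)^{i+1}$. Such an $f$ can be chosen below any given positive continuous function on $[0,T)$. Thus there is no upper bound on the rate of collapse from smooth data. Every admissible rate is faster than all powers of $(T-t)^{-1}$, so none of these solutions is self-similar. For $\gamma=1$, parts (3) and (4) of Theorem \ref{thm1} show that Shu's initial state is reached in finite time, to infinite order at the center.
\end{remark}

\begin{remark}
The perturbation in Theorem \ref{thm1} tends to zero as $\kappa_0\to\infty$. We do not prove that arbitrarily small perturbations of one fixed liquid star collapse. For the unbounded gaseous sphere $\brho_1$ this does follow: continue our solution by $\brho_{\kappa_0}$ for $r>R_{\kappa_0}$ and rescale. Then $\rho(0)/\brho_1-1$ and $u(0)$ are compactly supported and arbitrarily small in $C^k$. We do not claim that the collapse is stable, and our method does not cover $\frac65\le\gamma<\frac43$.
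\end{remark}

\subsection{Main ideas for the proof}

A solution close to $\brho_{\kappa(t)}$ is exposed to a growing mode with rate of order $\sqrt{\kappa(t)}$, and $\int^T\sqrt\kappa\,dt=\infty$. We therefore do not construct it forward in time. For subsonic flow, \eqref{rad} is also hyperbolic with $r$ as the evolution variable. We prescribe the density on the axis $r=0$ for all times and solve outward. In this direction the static solutions are stable, since they converge to $\brho_\infty$ at the relative rate $(a/r)^\beta$. At a fixed radius, even an infinite change of the central density is then a perturbation of size $\kappa_0^{-\beta/\alpha}=\eps$. This is where $\gamma<\frac65$ is used. The axis is a singular line for the equations. We treat it with an approximate solution whose error vanishes there to infinite order, uniformly in time.

Exchanging time and space is a classical device in the control of one-dimensional hyperbolic systems \cite{Cir,Li}. Successive corrections of a concentrating static solution were used in \cite{KST}. See \cite{MRR,Col} for concentration in energy supercritical semilinear equations.

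We choose the central density symmetric about $t=T$. The construction then continues through the singularity and gives a star that rebounds. On this solution the instability becomes useful. A perturbation along the fastest mode has size about $\exp(-\lambda\int_t^{t_1}\sqrt\kappa)$ with $\lambda>0$, so it vanishes at $t=T$ and not at $t=t_1$. This is the mechanism of \cite{JS,Vis,ABC}, here on a slowly varying background. The quasilinear terms lose derivatives. In the spirit of \cite{GS,HM}, we commute the equation with time derivatives and show that the amplitude of the growing mode controls all higher energies.

\subsection{Outline of the paper}

Section \ref{sec2} gives two forms of the equations, and Section \ref{sec3} collects properties of the static solutions. We solve the equations outward from the axis in Section \ref{sec4} and prove Theorem \ref{thm1} in Section \ref{sec5}. Section \ref{sec6} contains the estimates for perturbations of the rebounding star. Theorem \ref{thm2} is proved in Section \ref{sec7}.

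We use the standard theory of symmetrizable hyperbolic systems \cite[Chapter 2]{Maj}: local existence, continuous dependence, finite speed of propagation, and the Moser inequalities. In particular, a smooth solution continues, with bounds on all Sobolev norms, as long as it stays bounded in $C^1$ and in a compact subset of the state space.

\section{Quasilinear equations in spherical symmetry}\label{sec2}

We introduce $U=(\theta,v,\sigma)$ and two functions of $(r,U)$ by
\[
\theta=\log\rho,\qquad v=\frac uc,\qquad \sigma=\log\frac m{4\pi r^3},\qquad
G=\frac{m}{rc^2}=\frac{4\pi}\gamma r^2e^{\sigma-(\gamma-1)\theta},\qquad D=e^{\theta-\sigma}.
\]

\begin{lemma}[\textbf{Evolution in the radial direction}]\label{lem:side}
For $r>0$ and $|v|<1$, the system \eqref{rad} is equivalent to
\begin{equation}\label{side}
r\partial_rU=rA(U)\partial_tU+F(r,U),
\end{equation}
where
\begin{gather*}
A=\begin{pmatrix}-c^{-1}J^{-1}\Xi^{-1}J&0\\0&0\end{pmatrix},\qquad
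J=\begin{pmatrix}1&0\\ \frac{\gamma-1}2v&1\end{pmatrix},\qquad
\Xi=\begin{pmatrix}v&1\\1&v\end{pmatrix},\\
F=\Big(\frac{2v^2-G}{1-v^2},\ \ v\,\frac{\frac{\gamma+1}2G-2-(\gamma-1)v^2}{1-v^2},\ \ D-3\Big).
\end{gather*}
The matrix $H=\operatorname{diag}(J^{\top}J,1)$ is positive definite and $HA$ is symmetric.
\end{lemma}

\begin{proof}
We have $(d\theta,c^{-1}du)^\top=J(d\theta,dv)^\top$. Dividing the first equation of \eqref{rad} by $\rho c$ and the second by $c^2$ gives
\[
\Xi J\,\partial_r\binom\theta v=-\frac1cJ\,\partial_t\binom\theta v-\frac1r\binom{2v}G .
\]
The third equation is $r\sigma_r=D-3$. Solving for the $r$ derivatives gives \eqref{side}. The nonzero block of $HA$ is $-c^{-1}J^\top\Xi^{-1}J$, which is symmetric.
\end{proof}

\begin{lemma}[\textbf{Wave equation for the gravitational field}]\label{lem:wave}
Suppose that $(\rho,u,m)$ solves \eqref{rad} and that $m_t=-4\pi r^2\rho u$. Then the vector field $M=mx/(4\pi r^3)$ satisfies $\div M=\rho$, $M_t=-\rho u$ and
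\begin{equation}\label{wave}
M_{tt}+\calT_uM_t-b\nabla\rho-4\pi\rho M=0,
\end{equation}
where $b:=c^2-|u|^2$ and $\calT_uY:=u\div Y+u\cdot\nabla Y$.
\end{lemma}

\begin{proof}
The momentum equation gives $M_{tt}=\div(\rho u\otimes u)+c^2\nabla\rho+4\pi\rho M$. Since $u$ and $\nabla\rho$ are parallel, $\div(\rho u\otimes u)=\calT_u(\rho u)-|u|^2\nabla\rho$.
\end{proof}

A radial vector field $Y$ is curl free, so $\nabla\div Y=\Delta Y$. The radial component of $\calT_uY$ is $2u(Y_r+Y/r)$.

\section{Analytic tools}\label{sec3}

For $1\le\kappa\le\infty$ let $\bar U_\kappa=(\bth_\kappa,0,\bar\sigma_\kappa)$ correspond to $\brho_\kappa$, with $a=0$ when $\kappa=\infty$. A bar denotes a quantity evaluated on this solution. Constants in this section depend only on $\gamma$ and the indicated indices.

\begin{lemma}\label{lem:stat}
For all $r>0$,
\begin{equation}\label{size}
\brho_\kappa\approx(r+a)^{-\alpha},\qquad \bar c\approx(r+a)^{1-\alpha/2},\qquad \bar G\approx\frac{r^2}{(r+a)^2},\qquad \bar D\approx1 .
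\end{equation}
If $\kappa<\infty$, then $\bar c\,|\partial_r\bth_\kappa|\lesssim\sqrt\kappa$ and
\begin{equation}\label{dkappa}
|(\kappa\partial_\kappa)^i\bar U_\kappa(r)|\le C_i\min\{1,(a/r)^\beta\},\qquad i\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
The bounds \eqref{size} follow from \eqref{scal} and $\brho_1/\brho_\infty\to1$. The next bound follows from $r\partial_r\bth_\kappa=-\bar G$.

Put $(\Theta,\Sigma)=(\bth_1+\alpha\log r,\bar\sigma_1+\alpha\log r)$. These functions solve
\[
r\partial_r(\Theta,\Sigma)=(\alpha-G,\ \alpha-3+D),\qquad G=\tfrac{4\pi}\gamma e^{\Sigma-(\gamma-1)\Theta},\quad D=e^{\Theta-\Sigma},
\]
which is autonomous in $\log r$. As $r\to\infty$ they converge to the equilibrium where $(G,D)=(\alpha,3-\alpha)$. The Jacobian of the vector field is
\begin{equation}\label{jac}
\begin{pmatrix}(\gamma-1)G&-G\\ D&-D\end{pmatrix}.
\end{equation}
At the equilibrium it has trace $-2\beta$ and determinant $2(3-\alpha)>\beta^2$. Its eigenvalues there are therefore distinct, with real part $-\beta$. So the convergence has rate $r^{-\beta'}$ for every $\beta'<\beta$. Inserting this in the quadratic remainder improves the rate to $r^{-\beta}$.

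For $i\ge1$, the derivative $(r\partial_r)^i(\Theta,\Sigma)$ is a polynomial in $(G,D)$ that vanishes at the equilibrium. It is thus $O(\min\{1,r^{-\beta}\})$. This proves \eqref{dkappa}, because $\bth_\kappa=\Theta(r/a)-\alpha\log r$ and $\bar\sigma_\kappa=\Sigma(r/a)-\alpha\log r$.
\end{proof}

\begin{lemma}\label{lem:prop}
Let $s:=\frac32\alpha-3$, so that $0\le s<1-\beta$. The propagator of the linear equation $r\partial_rV=F_U(r,\bar U_\kappa)V$ satisfies
\[
|\Pi_\kappa(r,r')|\lesssim(r/r')^{s},\qquad 0<r'\le r,\quad 1\le\kappa\le\infty .
\]
\end{lemma}

\begin{proof}
The inequality $s<1-\beta$ is equivalent to $\alpha<3$. At $v=0$ the matrix $F_U$ splits into a $v$ block and a $(\theta,\sigma)$ block. The $v$ equation is solved by $(r^2\brho_\kappa\bar c)^{-1}$. By \eqref{size} its propagator is bounded by a constant times
\[
\Big(\frac{r'}r\Big)^2\Big(\frac{r+a}{r'+a}\Big)^{s+2}\le\Big(\frac r{r'}\Big)^s .
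\]
The other block is \eqref{jac}. For $r\le a$ it differs by $O((r/a)^2)$ from a constant matrix with eigenvalues $0$ and $-3$. For $r\ge a$ it differs by $O((a/r)^\beta)$ from a constant matrix whose eigenvalues have negative real part. Both errors have bounded integrals against $dr/r$. By Gronwall's inequality this block has a bounded propagator.
\end{proof}

We turn to the linearization in time. For $\kappa<\infty$ and radial fields or scalars, put
\[
\langle Y,Y'\rangle=\int_{\bbR^3}\frac{Y\cdot Y'}{\brho_\kappa}\,dx,\qquad \|Y\|^2=\langle Y,Y\rangle .
\]
The linearization of \eqref{wave} at $\brho_\kappa$ is $Y_{tt}+L_\kappa Y=0$. The operator and its quadratic form are
\[
L_\kappa Y=-\brho_\kappa\nabla\Big(\frac{\bar c^2}{\brho_\kappa}\div Y\Big)-4\pi\brho_\kappa Y,\qquad
Q_\kappa(Y)=\|\bar c\div Y\|^2-4\pi\int|Y|^2dx .
\]
For a radial field $Y\in C_c^\infty$, the field $X=\bar c\brho_\kappa^{-1/2}Y$ is curl free, so $\|\nabla X\|_{L^2}=\|\div X\|_{L^2}$. With Lemma \ref{lem:stat} this gives
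\begin{equation}\label{korn}
\|\bar c\nabla Y\|\lesssim\|\bar c\div Y\|+\sqrt\kappa\,\|Y\| .
\end{equation}
Given a field $Y$ at $\kappa=1$, let $Y_\kappa$ be the positive multiple of $Y(\cdot/a)$ with the same norm. Then $Q_\kappa(Y_\kappa)=\kappa Q_1(Y)$. At $\kappa=1$, let $\calV$ be the completion of the radial $C_c^\infty$ fields in the norm $\|Y\|+\|\bar c\div Y\|$.

The following lemma is the whole-space version of the instability found in \cite{Lam1}.

\begin{lemma}[\textbf{The fastest growing mode}]\label{lem:mode}
There are $0<\mu<\lambda$ and $C$ with the following property. For every small $\delta>0$ there is a radial field $\phi\in C_c^\infty$, with $\|\phi\|=1$ and $\|\phi\|_{\calV}\le C$, such that for all $\kappa$ and all radial $Y\in C_c^\infty$,
\begin{gather}
Q_\kappa(Y)+\mu^2\kappa\|Y\|^2+\lambda^2\kappa\langle Y,\phi_\kappa\rangle^2\ge0,\label{gap}\\
|Q_\kappa(Y,\phi_\kappa)+\lambda^2\kappa\langle Y,\phi_\kappa\rangle|\le C\delta\sqrt\kappa\,\big(\|\bar c\div Y\|+\sqrt\kappa\|Y\|\big).\label{eig}
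\end{gather}
\end{lemma}

\begin{proof}
By scaling we take $\kappa=1$. The embedding $\calV\subset L^2(dx)$ is compact, by \eqref{korn}, Rellich's theorem and $\brho_1\to0$. Hence the negative spectrum of the closed form $Q_1$ consists of isolated eigenvalues of finite multiplicity. For $Y=f(r)x/r^3$ we have
\[
Q_1(Y)=16\pi^2\int_0^\infty\Big(\frac{f'^2}{\bar G\bar D}-\frac{f^2}{r^2}\Big)dr .
\]
At infinity $\bar G\bar D\to\alpha(3-\alpha)>\frac14$. Since $\frac14$ is the sharp constant in Hardy's inequality, which is dilation invariant, $Q_1$ takes negative values. Let $-\lambda^2$ be the lowest eigenvalue. If $f$ corresponds to an eigenfunction, so does $|f|$. Then $f$ has no zero in $(0,\infty)$, by uniqueness for the eigenvalue ODE. The eigenvalue is therefore simple.

Let $\phi_*$ be a unit eigenfunction. There is $0<\mu_0<\lambda$ with $Q_1(Y)\ge-\mu_0^2\|Y\|^2$ for $Y\perp\phi_*$. This gives \eqref{gap} with $(\mu_0,\phi_*)$ in place of $(\mu,\phi)$. Fix $\mu\in(\mu_0,\lambda)$ and choose a unit $\phi\in C_c^\infty$ with $\|\phi-\phi_*\|_\calV\le\delta$. Then \eqref{eig} holds, and \eqref{gap} holds once $2\delta\lambda^2\le\mu^2-\mu_0^2$.
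\end{proof}

\section{The Cauchy problem from the axis}\label{sec4}

Fix an admissible $\ell$. We extend it to $\bbR$ by $\ell(t)=0$ for $t<0$, $\ell(T)=\infty$, and $\ell(t)=\ell(2T-t)$ for $t>T$. Put
\[
\kappa(t)=\kappa_0e^{\ell(t)},\qquad a(t)=a_0e^{-\ell(t)/\alpha},\qquad a_0=\kappa_0^{-1/\alpha},\qquad \bar U(t,r)=\bar U_{\kappa(t)}(r).
\]
Note that $\eps=a_0^\beta$. In Sections \ref{sec4} and \ref{sec5} all constants are independent of $\kappa_0\ge1$.

A smooth function $f$ on $\bbR\times(0,R_\infty]$, depending on $\kappa_0$, is said to belong to $S^j$ if
\begin{equation}\label{class}
|\partial_t^if(t,r)|\le C_{i,\eta}\,r^j(a_0/r)^\eta\qquad\text{for all }i\ge0,\ 0<\eta\le\beta .
\end{equation}
The choice $\eta=\beta$ gives the bound $C_i\eps r^{j-\beta}$. We have $S^{j+1}\subset S^j$. Using $\eta/2$ for each factor, we also have $S^jS^k\subset S^{j+k}$.

\begin{proposition}\label{prop:side}
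If $\kappa_0$ is large, \eqref{side} has a smooth solution $U$ on $\bbR\times(0,R_\infty]$ with $|U-\bar U|\le\frac12$ and the following properties.
\begin{enumerate}[\quad(1)]
\item $v\in S^1$, while $\theta-\bth$, $r\partial_r(\theta-\bth)$ and $\sigma-\bar\sigma$ belong to $S^2$.
\item $U=\bar U_{\kappa_0}$ for $t\le T/2-C_*r$, with a constant $C_*$.
\item $|U(T,r)-\bar U_\infty(r)|\le C_N\eps r^N$ for every $N$.
\end{enumerate}
\end{proposition}

The proof needs three lemmas. By \eqref{size}, the functions $c^{-1}$, $G$ and $D$ are bounded on the set
\begin{equation}\label{tube}
\{(t,r,U):\ 0<r\le R_\infty,\ |U-\bar U(t,r)|\le\tfrac12\}.
\end{equation}
Hence $A$, $F$, $H$, $H^{-1}$ and all their $U$ derivatives are bounded there.

\begin{lemma}\label{lem:Ubar}
The function $\bar U$ is smooth on $\bbR\times(0,R_\infty]$. Its derivative $\partial_t\bar U$ belongs to $S^0$, is supported in $I:=\{T/2\le t\le3T/2\}$, and vanishes to infinite order at $t=T$.
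\end{lemma}

\begin{proof}
Let $t\ne T$, $i\ge1$ and $0<\eta\le\beta$. The chain rule, \eqref{adm} and \eqref{dkappa} give
\[
|\partial_t^i\bar U|\le C_{i,\eta}e^{\eta\ell/(2\alpha)}(a/r)^\eta=C_{i,\eta}e^{-\eta\ell/(2\alpha)}(a_0/r)^\eta .
\]
This tends to zero as $t\to T$, and $\bar U$ is continuous at $t=T$. So $\bar U$ is smooth in $t$. Smoothness in $r$ follows from $r\partial_r\bar U=F(r,\bar U)$.
\end{proof}

Let $\Phi$ be $A$, $F$ or one of their $U$ derivatives, and let $V\in S^1$ with $|V|\le\frac12$. By the lemma, $\Phi(r,\bar U+V)$ is bounded and its time derivative is in $S^0$. Multiplication by it therefore preserves each class $S^j$. We write
\[
\calL=r\partial_r-F_U(r,\bar U),\qquad \calR(U)=r\partial_rU-rA(U)\partial_tU-F(r,U).
\]

\begin{lemma}\label{lem:inv}
If $f\in S^j$ with $j\ge1$, then
\[
V(t,r)=\int_0^r\Pi_{\kappa(t)}(r,r')f(t,r')\frac{dr'}{r'}
\]
solves $\calL V=f$, and $V,\ r\partial_rV\in S^j$.
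\end{lemma}

\begin{proof}
First replace the lower limit by $r_*>0$. Since $j-\eta\ge1-\beta>s$, Lemma \ref{lem:prop} gives \eqref{class} for $V$ with $i=0$, uniformly in $r_*$. The function $\partial_t^iV$ vanishes at $r_*$ and solves
\[
\calL\partial_t^iV=\partial_t^if+\sum_{l=1}^i\binom il\,\partial_t^l\big[F_U(r,\bar U)\big]\,\partial_t^{i-l}V .
\]
By induction the right side is $O(r^j(a_0/r)^\eta)$ for each $\eta$, and so is $\partial_t^iV$. Now let $r_*\to0$. The bound for $r\partial_rV$ comes from the equation.
\end{proof}

\begin{lemma}[\textbf{Approximate solution}]\label{lem:app}
There is a smooth $\Uap$ with $|\Uap-\bar U|\le\frac14$ and $\calR(\Uap)\in S^N$ for all $N$. It satisfies (1) of Proposition \ref{prop:side}, and it equals $\bar U$ outside $I$ and at $t=T$.
\end{lemma}

\begin{proof}
Set $U_0=\bar U$. Then $\calR(U_0)=(0,r\bth_t/\bar c,0)\in S^1$. Fix $\chi\in C_c^\infty([0,1))$ equal to $1$ near $0$. Suppose that $U_{j-1}-\bar U\in S^1$ and $\calR(U_{j-1})\in S^j$. Let $V_j\in S^j$ be the solution of $\calL V_j=-\calR(U_{j-1})$ given by Lemma \ref{lem:inv}, and put
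\[
\hat V_j=\chi(r/\varrho_j)V_j,\qquad U_j=U_{j-1}+\hat V_j .
\]
We choose $\varrho_j\le1/j$, independent of $\kappa_0$, so small that
\begin{equation}\label{borel}
|\partial_t^i\hat V_j|+|r\partial_r\partial_t^i\hat V_j|\le2^{-j-2}r^{j-1/4}(a_0/r)^\eta\qquad\text{for }i\le j,\quad \beta/j\le\eta\le\beta .
\end{equation}
It suffices to arrange this at the two extreme values of $\eta$. In particular $|U_j-\bar U|\le\frac14$. We have
\begin{align*}
\calR(U_j)={}&\calL(\hat V_j-V_j)-r\big[A(U_j)\partial_tU_j-A(U_{j-1})\partial_tU_{j-1}\big]\\
&-\big[F(r,U_j)-F(r,U_{j-1})-F_U(r,\bar U)\hat V_j\big].
\end{align*}
The first term is in $S^j$ and vanishes for small $r$, so it is in $S^{j+1}$. The second is in $rS^j$, and the third is a sum of terms in $S^1S^j$. Thus $\calR(U_j)\in S^{j+1}$, and the induction continues.

The sum $\Uap=\bar U+\sum_j\hat V_j$ is locally finite. By \eqref{borel}, both $\Uap-U_j$ and $r\partial_r(\Uap-U_j)$ are in $S^{j+1}$. Hence $\calR(\Uap)\in S^{j+1}$ for every $j$. Since $F_U(r,\bar U)$ is block diagonal, $V_1$ has only a $v$ component, and (1) follows. Finally, Lemma \ref{lem:Ubar} and induction show that each $V_j$ is supported in $I$ and vanishes to infinite order at $t=T$.
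\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:side}]
We look for $U=\Uap+W$. The equation for $W$ has the form
\begin{equation}\label{Weq}
r\partial_rW-A(\Uap+W)\,r\partial_tW=\Psi(t,r,W)W-\calR(\Uap).
\end{equation}
For $i\ge1$ we have $|(r\partial_t)^i\Uap|\le C_i$, because $\partial_t\Uap\in S^0$. So for $|W|\le\frac14$, the matrices $A$, $H$ and $\Psi$ are bounded together with all their derivatives with respect to $r\partial_t$ and $W$.

We solve \eqref{Weq} for $r\ge r_*>0$ with $W=0$ at $r=r_*$. Define
\[
\|f\|_{k,r}^2=\sum_{i\le k}\int_\bbR|(r\partial_t)^if|^2\frac{dt}r,\qquad
e_k(r)=\sum_{i\le k}\int_\bbR H(U)(r\partial_t)^iW\cdot(r\partial_t)^iW\,\frac{dt}r .
\]
The first is the $H^k$ norm in the variable $t/r$, so the Sobolev and Moser inequalities hold with constants independent of $r$. Suppose that
\begin{equation}\label{bootW}
|W|+|r\partial_tW|\le\tfrac14 .
\end{equation}
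Then $e_k\approx\|W\|_{k,r}^2$. The matrix $r\partial_t(HA)$ is bounded, and by \eqref{side} so is $r\partial_rH$. We apply $(r\partial_t)^i$ to \eqref{Weq}, multiply by $H(r\partial_t)^iW$ and integrate by parts in $t$. Differentiating the powers of $r$ costs only $C_ke_k$. The Moser inequalities bound the commutators and the term $\Psi W$ by $C_k\|W\|_{k,r}$. Since $\calR(\Uap)$ is supported in $I$, we obtain
\[
r\frac{de_k}{dr}\le C_ke_k+C_k\|\calR(\Uap)\|_{k,r}^2\le C_ke_k+C_{k,N}\eps^2r^{2N}.
\]
Here $N$ is arbitrary and $C_k$ does not depend on $N$. For $2N>C_k$, Gronwall's inequality gives
\begin{equation}\label{Wb}
e_k(r)\le C_{k,N}\eps^2\int_{r_*}^r\Big(\frac r{r'}\Big)^{C_k}r'^{2N}\frac{dr'}{r'}\le C'_{k,N}\eps^2r^{2N}.
\end{equation}
With $k=2$ and $\eps$ small this improves \eqref{bootW}. So $W$ exists up to $r=R_\infty$, and \eqref{Wb} holds for all $k$, uniformly in $r_*$.

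Along a sequence $r_*\to0$ we obtain a smooth solution with $|\partial_t^iW|\le C_{i,N}\eps r^N$ for all $i$ and $N$. By \eqref{Weq}, $r\partial_rW$ obeys the same bounds. With Lemma \ref{lem:app} this gives (1) and (3). Part (2) follows from finite speed of propagation, since $A$ is bounded on \eqref{tube}.
\end{proof}

\section{Collapse}\label{sec5}

Let $(\rho,u,m)$ be the solution of \eqref{rad} given by Proposition \ref{prop:side}. Since $m\lesssim r^{3-\alpha}$, the function $m$ is the enclosed mass. By \eqref{rad}, the quantity $m_t+4\pi r^2\rho u$ does not depend on $r$. It tends to zero with $r$, because $|m_t|\lesssim r^{3-\alpha-\eta}$ for small $\eta$ and $|r^2\rho cv|\lesssim r^{1-\beta-s}$. Therefore
\begin{equation}\label{uform}
m_t=-4\pi r^2\rho u,\qquad u=-re^{\sigma-\theta}\sigma_t\in S^1,
\end{equation}
and Lemma \ref{lem:wave} applies for $r>0$.

For $t_*\ne T$, with $\kappa_*=\kappa(t_*)$ and $a_*=a(t_*)$, the rescaled field
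\begin{equation}\label{resc}
M^*(t',y)=(\kappa_*a_*)^{-1}M\big(t_*+\kappa_*^{-1/2}t',\,a_*y\big)
\end{equation}
also solves \eqref{wave}.

\begin{lemma}[\textbf{Regularity at the center}]\label{lem:center}
For $t\ne T$ the functions $\rho,u,M$ are smooth in $(t,x)$ across $x=0$. For $r\le R_\infty/2$, each of their derivatives is bounded by a constant times a power of $\kappa(t)$. At $t'=0$, each derivative of $M^*$ is bounded on compact sets of $y$, uniformly as $t_*\to T$.
\end{lemma}

\begin{proof}
Fix $t\ne T$. By Proposition \ref{prop:side}(1), every $\partial_t^i\rho$ is Lipschitz in $x$, with norm bounded by a power of $\kappa$. The functions $\rho$ and $b=c^2(1-v^2)$ are bounded below.

Suppose that all $\partial_t^i\rho$ are in $C^{k,1/2}$ on a ball. Since $\div M=\rho$ and $\operatorname{curl}M=0$, the Schauder estimates put all $\partial_t^iM$ in $C^{k+1,1/2}$ on a slightly smaller ball. Then $u=-M_t/\rho$ and
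\[
\nabla\rho=b^{-1}\big(M_{tt}+\calT_uM_t-4\pi\rho M\big)
\]
are in $C^{k,1/2}$ together with all their time derivatives. So all $\partial_t^i\rho$ are in $C^{k+1,1/2}$. The bounds at each step are polynomial in finitely many earlier bounds. This proves the first two claims.

For $M^*$, the Lipschitz bounds and lower bounds that start the induction are uniform on each fixed ball, by \eqref{scal} and \eqref{adm}. The same argument gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We call the above solution the inner solution and mark it by a superscript. On any region $r\ge r_1>0$, all derivatives of $U^{\rm in}-\bar U_{\kappa_0}$ and of $\bar U-\bar U_{\kappa_0}$ are $O(\eps)$. For the functions and their time derivatives this follows from Lemma \ref{lem:Ubar} and Proposition \ref{prop:side}. The equations then give the $r$ derivatives.

\smallskip
\noindent{\bf Step 1: The initial data.} Let $d=R_\infty/8$, and take $\kappa_0$ so large that $R_{\kappa_0}>7d$. Let $\chi_0$ be a smooth cutoff equal to $1$ for $r\le4d$ and to $0$ for $r\ge5d$. We set
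\[
m_0=\bar m_{\kappa_0}+\chi_0\big(m^{\rm in}(0)-\bar m_{\kappa_0}\big),\qquad \rho_0=\frac{\partial_rm_0}{4\pi r^2},\qquad u_0=\chi_0u^{\rm in}(0).
\]
The total mass is unchanged. By Proposition \ref{prop:side}(2), the perturbation vanishes for $r\le T/(2C_*)$. This gives (1).

\smallskip
\noindent{\bf Step 2: The outer solution.} Consider the system
\begin{equation}\label{fw}
\theta_t=-\zeta\Big(u\theta_r+u_r+\frac{2u}r\Big),\qquad
u_t=-\zeta\Big(uu_r+c^2\theta_r+\frac m{r^2}\Big),\qquad m_t=-4\pi\zeta r^2e^\theta u,
\end{equation}
where $\zeta\in C_c^\infty((d/2,8d))$, $0\le\zeta\le1$, and $\zeta=1$ on $[d,7d]$. It is symmetrized by $\operatorname{diag}(c^2,1,1)$. The static solution $(\bth_{\kappa_0},0,\bar m_{\kappa_0})$ solves it, and is bounded in every $C^k([d/2,8d])$ uniformly in $\kappa_0$. For small $\eps$, the solution with the data of Step 1 thus exists for $0\le t\le1$ and stays within $O(\eps)$ of the static one.

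Its characteristic speeds are bounded by a constant $c_*$ that depends only on $\gamma$. We fix $T_0\le\frac12$ with $2T_0c_*<d$. On $[d,7d]$ we have $\partial_t(m_r-4\pi r^2\rho)=0$, so the outer solution solves \eqref{rad} there.

\smallskip
\noindent{\bf Step 3: Gluing.} By \eqref{uform} the inner solution solves \eqref{fw} on $[d,4d]$, where it has the same data as the outer solution. Let $0\le t\le2T$. By finite speed of propagation the two solutions agree on $[2d,3d]$, and the outer solution is static for $r\ge6d$. We use the inner solution for $r\le3d$, the outer solution on $[2d,7d]$, and the static star on $[6d,R_{\kappa_0}]$.

By Lemma \ref{lem:center}, the result is a solution of \eqref{EP}--\eqref{BC} for $0\le t\le2T$ that is smooth except at $(T,0)$. Parts (2), (3) and (4) follow from Proposition \ref{prop:side}, \eqref{uform} and $\beta\le\frac12$ for $r\le3d$, and from the $O(\eps)$ bounds for $r\ge 3d$.
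\end{proof}

\section{A priori estimates after the collapse}\label{sec6}

From now on $\kappa_0$ is fixed, and $(\rho,u,M)$ is the solution just constructed. We work in
\[
\Gamma=\{T<t\le T+\tau,\ \ r\le(t-T)^{1/2}\},
\]
with $\tau$ small. We write $\kappa=\kappa(t)$, $\Lambda=\sqrt\kappa$ and $\brho=\brho_{\kappa(t)}$, and we use the weighted norm of Section \ref{sec3} at this value of $\kappa$. Fix $\delta$ and $\phi$ as in Lemma \ref{lem:mode}.

Let $M+Z$ be another smooth radial solution of \eqref{wave} on some time interval, with $Z$ supported in $\Gamma$. We mark its density, velocity and coefficient $b$ by a tilde, so that
\begin{equation}\label{tilde}
\tilde\rho=\rho+\div Z,\qquad \tilde u=u-(Z_t+u\div Z)/\tilde\rho .
\end{equation}
We use the norms
\begin{gather*}
N_k^2=\sum_{j\le k}\kappa^{-j}\Big(\|\partial_t^{j+1}Z\|^2+\|\bar c\div\partial_t^jZ\|^2+\kappa\|\partial_t^jZ\|^2\Big),\qquad
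\tn Z_k=\sum_{|\nu|\le k+1}\|\partial_{t,x}^\nu Z\|_{L^2(dx)}.
\end{gather*}
The amplitude $p$ of the growing mode and the energies $E_j$ are defined by
\begin{gather*}
q=\Lambda\langle Z,\phi_\kappa\rangle,\qquad p=\langle Z_t,\phi_\kappa\rangle+\lambda q,\\
E_0=\|Z_t\|^2+Q_\kappa(Z)+2\mu^2\kappa\|Z\|^2+\lambda^2q^2,\\
E_j=\kappa^{-j}\Big(\|\partial_t^{j+1}Z\|^2+\|\tilde b^{1/2}\div\partial_t^jZ\|^2\Big),\qquad j\ge1 .
\end{gather*}
The symbol $o(1)$ denotes a quantity that tends to zero as $t\downarrow T$, uniformly in $Z$. It may depend on $k$ and $\phi$.

\begin{proposition}\label{prop:ap}
For every $k\ge6$ there are $n_k$ and $C_k$ such that the following holds for $t$ close to $T$. If
\begin{equation}\label{small}
\tn Z_k\le\kappa^{-n_k},
\end{equation}
then $\tn Z_k\le\kappa^{C_k}N_k$, $N_k^2\approx\sum_{j\le k}E_j$, and
\begin{align}
\Lambda^{-1}p'&\ge\lambda p-C\delta E_0^{1/2}-o(1)N_k,\label{ap1}\\
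\Lambda^{-1}E_0'&\le2\mu E_0+\lambda p^2+o(1)N_k^2,\label{ap2}\\
\Lambda^{-1}E_j'&\le8\pi E_j^{1/2}E_{j-1}^{1/2}+o(1)N_k^2,\qquad1\le j\le k.\label{ap3}
\end{align}
The constant $C$ in \eqref{ap1} depends only on $\gamma$.
\end{proposition}

We first describe the background and the equation for $Z$. Call a function $f$ on $\Gamma$ \emph{slow} if $|\partial_t^if|\le C_{i,\eta}\kappa^\eta$ for all $i\ge0$ and $\eta>0$. Sums and products of slow functions are slow.

\begin{lemma}\label{lem:slow}
On $\Gamma$ we have $u/\bar c=o(1)$ and $b/\bar c^2=1+o(1)$. All real powers of $\rho/\brho$ are slow, and so are
\[
\ell',\quad \bth_t,\quad r\bth_r,\quad \frac1{\bar c},\quad \frac{\bar c\,\bth_r}\Lambda,\quad \frac ur,\quad u_r,\quad \bar c\,(\theta-\bth)_r,\quad \frac{\rho-\brho}\Lambda,\quad \frac b{\bar c^2},\quad \bar c\,\Big(\frac b{\bar c^2}\Big)_r .
\]
\end{lemma}

\begin{proof}
The first sentence follows from Theorem \ref{thm1}(3), whose proof covers $t\le2T$, since $r\to0$ on $\Gamma$ as $t\downarrow T$. By \eqref{adm} and \eqref{dkappa}, the functions $\ell'$ and $\partial_t\bar U$ are slow. With $r\bth_r=-\bar G$ and Lemma \ref{lem:stat}, this treats the first five entries.

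Elements of $S^1$ are slow, and hence so are the powers of $\rho/\brho$. The formula \eqref{uform} treats $u/r$, and then $u_r=-\theta_t-(u/r)(r\theta_r+2)$ is slow. For the next two entries we use Proposition \ref{prop:side}(1) with $\bar c\lesssim r^{-1/4}$ and $\brho\lesssim\Lambda r^{-5/4}$. The last two follow from $b/\bar c^2=(\rho/\brho)^{\gamma-1}-u^2/\bar c^2$.
\end{proof}

\begin{lemma}[\textbf{Equation for the perturbation}]\label{lem:Zeq}
If $|Z|+|Z_t|+|\div Z|$ is small, then
\begin{equation}\label{Zeq}
Z_{tt}+\calT_{\tilde u}Z_t-\tilde b\nabla\div Z-\brho\,\nabla(b/\brho)\div Z-4\pi\brho Z=\calE Z+\calQ .
\end{equation}
Here $\calE Z=f_1\bar c\,(\div Z)\,x/r+f_2Z_t+f_3\Lambda Z$ with slow functions $f_1,f_2,f_3$. The term $\calQ$ is a smooth function of $(t,x,Z,Z_t,\div Z)$ that vanishes to second order in the last three arguments. Each of its derivatives is bounded by a power of $\kappa$.
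\end{lemma}

\begin{proof}
Subtracting the two copies of \eqref{wave} gives
\[
Z_{tt}+\calT_{\tilde u}Z_t-\tilde b\nabla\div Z=-\calT_{\tilde u-u}M_t+(\tilde b-b)\nabla\rho+4\pi\tilde\rho Z+4\pi M\div Z .
\]
The linear part of $\tilde u-u$ is $w=-(Z_t+u\div Z)/\rho$. The linear part of $(\tilde b-b)\nabla\rho$ is $\nabla(c^2)\div Z-2(u\cdot w)\nabla\rho$. So \eqref{Zeq} holds with
\[
\calE Z=-\calT_wM_t-2(u\cdot w)\nabla\rho+4\pi(\rho-\brho)Z+\big(4\pi M+\nabla|u|^2+b\nabla\bth\big)\div Z .
\]
The first two terms add up to $2\rho w(u_r+u/r)$. By the momentum equation, the last bracket has the radial component
\[
uu_r-u_t-u^2\bth_r-c^2(\theta-\bth)_r .
\]
The form of $\calE$ now follows from Lemma \ref{lem:slow}. The bounds for $\calQ$ follow from Lemma \ref{lem:center}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ap}]
We take $n_k$ so large that $\tilde u-u$ and $\tilde b-b$ are $O(\kappa^{-2})$ together with their first derivatives. By \eqref{gap},
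\begin{equation}\label{E0}
E_0\ge\|Z_t\|^2+\mu^2\kappa\|Z\|^2\ge2\mu\Lambda|\langle Z,Z_t\rangle| .
\end{equation}
Also $\|\bar c\div Z\|^2\le Q_\kappa(Z)+4\pi\kappa\|Z\|^2$. Hence $E_0\approx N_0^2$, with constants that depend only on $\gamma$. Since $\tilde b\approx\bar c^2$, we also have $N_k^2\approx\sum_{j\le k}E_j$.

\smallskip
\noindent{\bf Step 1: Elliptic estimates.} We rewrite \eqref{Zeq} as
\[
\Delta Z=b^{-1}(Z_{tt}+\calT_uZ_t)+\text{linear terms of order at most one}+\text{nonlinear terms}.
\]
By Lemma \ref{lem:center}, all derivatives of the coefficients are bounded by powers of $\kappa$. Apply $\partial_t^i\nabla^l$ with $i+l\le k-1$. The linear terms on the right contain at most $k+1$ derivatives of $Z$, of which at most $l+1$ are spatial.

Each nonlinear term contains at least two factors that are derivatives of $Z$ of order at most $k+1$. At most one of these has order above $(k+3)/2$. Since $k\ge6$ and $H^2\subset L^\infty$, such a term is $O(\kappa^C\tn Z_k^2)$ in $L^2$.

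For compactly supported $f$ we have $\|\nabla^2f\|_{L^2}=\|\Delta f\|_{L^2}$. Starting from \eqref{korn}, induction on $l$ gives
\[
\tn Z_k\le\kappa^{C}N_k+\kappa^{C}\tn Z_k^2,
\]
with $C$ depending on $k$ but not on $n_k$. If $n_k$ is large, we get $\tn Z_k\le\kappa^{C_k}N_k$. After enlarging $n_k$ again, all nonlinear terms of the above type that occur below have norm $O(N_k)$.

\smallskip
\noindent{\bf Step 2: Higher order equations.} For $j\le k$, the field $Y=\partial_t^jZ$ satisfies
\begin{equation}\label{Yeq}
Y_{tt}+\calT_{\tilde u}Y_t-\tilde b\nabla\div Y-\brho\,\nabla(b/\brho)\div Y-4\pi\brho Y=R_j,
\end{equation}
where $R_j$ consists of $\partial_t^j(\calE Z+\calQ)$ and commutators. We claim that, for every $\eta>0$,
\begin{equation}\label{Rj}
\|R_j\|\lesssim\kappa^\eta\Lambda^jN_k\quad(j\le k),\qquad
\|\bar c^2\nabla\div\partial_t^jZ\|\lesssim\Lambda^{j+1}N_k\quad(j\le k-1).
\end{equation}
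Note that
\begin{equation}\label{coef}
\brho\,\nabla(b/\brho)=(\gamma-2)\,b\nabla\bth+\bar c^2\nabla(b/\bar c^2).
\end{equation}
This is $O(\Lambda\bar c)$, and it equals $\Lambda\bar c$ times a slow function. So for each $j$ the second bound in \eqref{Rj} follows from the first, by \eqref{Yeq} and \eqref{korn}.

We prove the first bound by induction on $j$. The nonlinear terms in $R_j$ are of the type treated in Step 1. The term $\partial_t^j(\calE Z)$ is bounded by Lemma \ref{lem:Zeq}. By Lemma \ref{lem:slow}, the linear commutators are bounded by $\kappa^\eta$ times
\[
\sum_{i<j}\Big(\|\bar c\nabla\partial_t^{i+1}Z\|+\|\bar c^2\nabla\div\partial_t^iZ\|+\Lambda\|\bar c\div\partial_t^iZ\|+\kappa\|\partial_t^iZ\|\Big).
\]
This sum is $O(\Lambda^jN_k)$, by \eqref{korn} and the induction hypothesis. The claim follows.

\smallskip
\noindent{\bf Step 3: Higher order energies.} We pair \eqref{Yeq} with $Y_t$. Integration by parts gives
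\begin{gather*}
\langle\calT_{\tilde u}Y_t,Y_t\rangle=\langle(\tilde u\bth_r-\tilde u_r)Y_t,Y_t\rangle,\\
-\big\langle\tilde b\nabla\div Y+\brho\,\nabla(b/\brho)\div Y,\,Y_t\big\rangle
=\langle\tilde b\div Y,\div Y_t\rangle+\int Y_t\cdot\nabla\Big(\frac{\tilde b-b}{\brho}\Big)\div Y\,dx .
\end{gather*}
The functions $\tilde u\bth_r-\tilde u_r$, $\tilde b_t/\tilde b$, $\bth_t$ and $\kappa'/\kappa$ are $O(\kappa^\eta)$. With \eqref{Rj} we obtain, for $j\ge1$,
\[
E_j'=8\pi\kappa^{-j}\langle\brho Y,Y_t\rangle+O(\kappa^\eta)N_k^2 .
\]
We have $\brho\le\kappa$, $\|Y\|\le\Lambda^{j-1}E_{j-1}^{1/2}$ and $\|Y_t\|\le\Lambda^jE_j^{1/2}$. Taking $\eta=\frac14$ proves \eqref{ap3}.

\smallskip
\noindent{\bf Step 4: The growing mode.} By \eqref{Zeq}, $Z_{tt}+L_\kappa Z=R$ with
\[
R=R_0-\calT_{\tilde u}Z_t+(\tilde b-\bar c^2)\nabla\div Z+\brho\,\nabla\big((b-\bar c^2)/\brho\big)\div Z .
\]
Both $\tilde u/\bar c$ and $\tilde b/\bar c^2-1$ are $o(1)$. As in \eqref{coef}, the coefficient of $\div Z$ in the last term is $o(1)\Lambda\bar c$. So \eqref{korn} and \eqref{Rj} give $\|R\|=o(1)\Lambda N_k$.

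Time derivatives that fall on $\kappa$, $\brho$, $\bar c$ or $\phi_\kappa$ cost a factor $O(|\ell'|)=o(1)\Lambda$. Therefore
\begin{align*}
\Lambda^{-1}q'&=p-\lambda q+o(1)N_k,\\
\Lambda^{-1}p'&=-\Lambda^{-1}Q_\kappa(Z,\phi_\kappa)+\lambda(p-\lambda q)+o(1)N_k,\\
\Lambda^{-1}E_0'&=4\mu^2\Lambda\langle Z,Z_t\rangle+2\lambda^2q(p-\lambda q)+o(1)N_k^2 .
\end{align*}
By \eqref{eig}, $-\Lambda^{-1}Q_\kappa(Z,\phi_\kappa)=\lambda^2q+O(\delta E_0^{1/2})$. This gives \eqref{ap1}. The inequality \eqref{ap2} follows from \eqref{E0} and $2\lambda^2q(p-\lambda q)\le\lambda p^2$.
\end{proof}

\section{Non-uniqueness}\label{sec7}

We excite the growing mode at a time $t_*>T$ and then let $t_*\downarrow T$. For $h>0$, let $Z$ be the perturbation with the data
\begin{equation}\label{data}
Z(t_*)=h\phi_\kappa,\qquad Z_t(t_*)=\lambda\Lambda h\phi_\kappa,\qquad\text{so that}\quad p(t_*)=2\lambda\Lambda h .
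\end{equation}
To construct it locally in time, we solve the Euler equations with the force $-4\pi\tilde\rho\tilde M$, coupled to $\tilde M_t=-\tilde\rho\tilde u$. This is a symmetrizable hyperbolic system for $(\tilde\rho,\tilde u,\tilde M)$. It preserves spherical symmetry and the constraint $\div\tilde M=\tilde\rho$.

By \eqref{adm}, $a'$ is bounded, so $a(t)\lesssim t-T$. The data are thus supported in $\Gamma$ when $\tau$ is small. The lateral boundary of $\Gamma$ moves with speed $1/(2r)$, while $|u|+c\lesssim r^{-1/4}$. Hence $Z$ stays supported in $\Gamma$.

We fix $\mu_1\in(\mu,\lambda)$.

\begin{lemma}\label{lem:cone}
One can choose $\delta$ so that for every $k\ge6$ there are $\tau_k>0$ and $d_k$ with the following property. Let $T<t_*<T+\tau_k$. As long as $t\le T+\tau_k$ and $p\le\kappa^{-d_k}$, the solution with the data \eqref{data} stays smooth, satisfies \eqref{small}, and obeys
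\begin{equation}\label{grow}
p'\ge\mu_1\Lambda p>0 .
\end{equation}
\end{lemma}

\begin{proof}
At $t=t_*$ we have $E_0\le Cp^2$, with $C$ independent of $\delta$. We fix $K_0$ with $K_0^2>C$ and $2(\mu_1-\mu)K_0^2>\lambda+1$. Then we fix $\delta$, and with it $\phi$, so that the constant in \eqref{ap1} satisfies $C\delta K_0<(\lambda-\mu_1)/2$.

In the variables \eqref{resc}, the data are $h^*(\phi,\lambda\phi)$, where $h^*$ is $h$ times a fixed power of $\kappa$. It is small if $d_k$ is large. We compute the higher time derivatives at $t_*$ from the rescaled equation. By Lemma \ref{lem:center} they are $O(h^*)$ in every $C^l$, and they are supported in $\operatorname{supp}\phi$. Hence at $t=t_*$ we have $E_j\le C_jp^2$, uniformly in $t_*$, and \eqref{small} holds strictly. For $j\ge1$ we choose $K_j$ with $K_j^2>C_j$ and $\mu_1K_j\ge8\pi K_{j-1}$.

Assume as a bootstrap hypothesis that \eqref{small} holds, that $p>0$, and that
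\begin{equation}\label{cone}
E_j\le K_j^2p^2,\qquad 0\le j\le k .
\end{equation}
Then $N_k\lesssim p$, and \eqref{ap1} gives \eqref{grow} if $\tau_k$ is small. Suppose that equality holds in \eqref{cone} at some time. If $j=0$, then \eqref{ap2} gives
\[
\Lambda^{-1}(E_0-K_0^2p^2)'\le\big(2(\mu-\mu_1)K_0^2+\lambda+o(1)\big)p^2<0 .
\]
If $j\ge1$, then \eqref{ap3} gives
\[
\Lambda^{-1}(E_j-K_j^2p^2)'\le\big(8\pi K_jK_{j-1}-2\mu_1K_j^2+o(1)\big)p^2<0 .
\]
So equality is never reached. Moreover $\tn Z_k\lesssim\kappa^{C_k}p\le\kappa^{C_k-d_k}$, which improves \eqref{small} when $d_k\ge n_k+C_k+1$. Finally, \eqref{small} bounds $(\tilde\rho,\tilde u)$ in $C^1$ and gives $\tilde\rho\ge\rho/2$, so the solution can be continued.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Put $t_1=T+\tau_6$ and $\hat p=\kappa^{d_6}p$. Since $\kappa'/\kappa=o(1)\Lambda$, we may decrease $\tau_6$ so that \eqref{grow} makes $\hat p$ increasing. Fix $\omega\in(0,1)$.

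\smallskip
\noindent{\bf Step 1: Choice of the amplitude.} Let $T<t_*<t_1$. Consider the set of $h>0$ for which the solution exists on $[t_*,t_1]$ with $\hat p<1$. This set is bounded. By continuous dependence it is open and contains a maximal interval $(0,h_1)$, and $\hat p(t_1)\to0$ as $h\to0$.

For $h=h_1$ we have $\hat p\le1$ as long as the solution exists, up to the time $t_1$. By Lemma \ref{lem:cone} it exists on all of $[t_*,t_1]$. Since $h_1$ is not in the set and $\hat p$ increases, $\hat p(t_1)=1$. Hence some $h\in(0,h_1)$ gives $\hat p(t_1)=\omega$. We call this solution $Z^{t_*}$.

\smallskip
\noindent{\bf Step 2: The limit $t_*\downarrow T$.} By \eqref{grow},
\[
0<p(t)\le\exp\Big(-\mu_1\int_t^{t_1}\Lambda\,dt'\Big),\qquad t_*\le t\le t_1 .
\]
Since $|\ell'|=o(1)\Lambda$ and $\ell\to\infty$, we have $\ell(t)^{-1}\int_t^{t_1}\Lambda\,dt'\to\infty$ as $t\downarrow T$. So for each $k$ there is $0<\tau_k'\le\min\{\tau_k,\tau_6\}$, independent of $t_*$, such that $p\le\kappa^{-d_k}$ for $t\le T+\tau_k'$.

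Lemma \ref{lem:cone} gives $\tn{Z^{t_*}}_k\le\kappa^{-n_k}$ on $[t_*,T+\tau_k']$. On $[T+\tau_k',t_1]$ the background is smooth and \eqref{small} holds with $k=6$. Persistence of regularity then bounds $\tn{Z^{t_*}}_k$ there, uniformly in $t_*$.

A subsequence therefore converges in $C^\infty_{\rm loc}$ to a smooth perturbation $Z_\omega$ on $(T,t_1]$. It is supported in $\Gamma$, satisfies \eqref{small} with $k=6$, and has $\hat p(t_1)=\omega$. Different values of $\omega$ thus give different solutions.

\smallskip
\noindent{\bf Step 3: Passage through the singularity.} We set $Z_\omega=0$ for $t\le T$ and define $(\tilde\rho,\tilde u)$ by \eqref{tilde}. The closure of $\Gamma$ meets $\{t=T\}$ only at $x=0$, and it stays away from the surface. So $(\tilde\rho,\tilde u)$ is a smooth solution of \eqref{EP}--\eqref{BC} away from $(T,0)$. By \eqref{size}, \eqref{uform} and \eqref{small}, we have uniformly on $[0,t_1]$
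\[
\tilde\rho\lesssim r^{-\alpha},\qquad |\tilde u|\lesssim r^{1-\eta},\qquad |\nabla\tilde\psi|\lesssim r^{1-\alpha}
\]
for every small $\eta>0$. This proves (1).

Since $\alpha\gamma=2\alpha-2$, all densities, fluxes and sources in \eqref{weak} are bounded by $Cr^{2-2\alpha-\eta}$. This function is locally integrable in $\bbR^3$ for small $\eta$, because $\alpha<\frac52$. By dominated convergence, $\tilde\rho$, $\tilde\rho\tilde u$, $\tilde{\mathsf e}$ and $|\nabla\tilde\psi|^2$ are continuous in time with values in $L^1$.

The equations \eqref{weak} hold classically for $t\ne T$. When we integrate them against a test function over $|t-T|>\tau'$ and let $\tau'\to0$, the two boundary terms cancel. So they hold in distributions across $t=T$. In the same way, the mass and the total energy
\[
\int_{\calB(t)}\tilde{\mathsf e}\,dx-\frac1{8\pi}\int_{\bbR^3}|\nabla\tilde\psi|^2dx
\]
are constant on each side of $T$ and continuous at $T$. This proves (2).
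\end{proof}

\end{document}
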